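# Rational Points of Very General Hypersurfaces in Complex Projective Space

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. Slopes of the Bundle of Slanted Vector Fields. 2. Differentiation of Points and Flags in the Direction of the Coefficients. 3. Growth of the Excess with the Degree. 4. Height Inequalities. 5. From Bounded Height to Finiteness. 6. Integral Points of the Complement.

## 0. Introduction

We prove three theorems on the arithmetic of hypersurfaces. Let $X\subset\mathbb P^n$ be defined by a form $F=\sum_\nu a_\nu z^\nu$ of degree $d$. We call $X$ *very general* if the $a_\nu$ are complex numbers algebraically independent over $\mathbb Q$. This excludes only a countable union of proper subvarieties of the space of forms. The letter $K$ denotes any finitely generated subfield of $\mathbb C$ containing the $a_\nu$.

**Theorem 0.1.** *Let $n\ge3$ and $d\ge n+40$, and let $X$ be very general. The union $X'$ of the curves of degree $<n/10$ in $X$ is a proper closed subset of $X$. For every $K$, only finitely many points of $X(K)$ lie outside $X'$. In particular, $X(K)$ is never Zariski dense in $X$.*

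**Theorem 0.2.** *Let $n\ge3$ and $d\ge(3n+2)/2$, and let $X$ be very general. For every $K$, all but finitely many points of $X(K)$ lie on lines contained in $X$. Consequently, for $n\ge6$, a very general hypersurface of degree $d$ has finitely many points over every $K$ if and only if $d\ge 2n-2$.*

**Theorem 0.3.** *Let $n\ge2$ and $d\ge2n+1$, and let $X$ be very general. For every finitely generated subring $A$ of $\mathbb C$ containing the $a_\nu$, the affine scheme $\mathbb P^n_A-\{F=0\}$ has finitely many $A$-points.*

Theorem 0.3 fails for $d=2n$, where there are lines meeting $X$ in only two points [Za87].

Some cases remain open. A smooth hypersurface is of general type as soon as $d\ge n+2$, so Theorem 0.1 leaves at most $38$ degrees untreated in each dimension. The finiteness expected for $d\ge\max(2n-2,n+2)$ is not obtained for $(n,d)=(3,5),(4,6),(5,8)$. The method needs transcendental coefficients and says nothing about hypersurfaces defined over number fields.

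**0.4.** *The Conjectures of Bombieri, Lang and Vojta.* The Bombieri–Lang conjecture predicts that a variety of general type over a finitely generated field of characteristic zero has no dense set of rational points. Lang's strong form asks for one proper closed subset that contains all but finitely many points over each finitely generated extension. Lang also conjectured that a hyperbolic projective variety has only finitely many points over each such field [La86]. The counterpart for integral points is due to Lang and Vojta [Voj87]. Theorems 0.1–0.3 establish these predictions for very general hypersurfaces in the stated degrees.

Faltings proved the conjectures for subvarieties of abelian varieties [Fa94]. Over function fields, the known cases include varieties with ample cotangent bundle [No81] and ramified covers of abelian varieties [XY23]; see the survey [Xi26]. Smooth hypersurfaces of dimension at least two belong to none of these classes.

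The closest earlier result we know is Mourougane's [Mo12]. He shows that the sections of a generic, sufficiently moving family of hypersurfaces of high degree lie in a proper closed subset. A function field form of the Lang–Vojta conjecture for very general log pairs is studied in [Ab26]. We have not found any case of the three theorems in the literature, although the range $d\ge2n+1$ of Theorem 0.2 needs only the simplest part of our argument.

The geometric side is better understood. Generic hypersurfaces of high degree are hyperbolic [Si15], [Br17]. Their curves of low genus were studied in [Cl86], [Ei88], [Vo96], [CR04], and complements in [PR07]. Coskun and Riedl [CR22] proved algebraic hyperbolicity outside the lines for $d\ge(3n+2)/2$, which is the range of Theorem 0.2.

**0.5.** *Slanted Vector Fields Applied to a Rational Point.* The key idea of [Si15], which has its origin in the work of Clemens, Ein and Voisin, is to differentiate in the direction of the coefficients. The universal hypersurface carries the slanted vector fields
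$$z_q\frac{\partial}{\partial a_{\lambda+e_p}}-z_p\frac{\partial}{\partial a_{\lambda+e_q}}\qquad(|\lambda|=d-1),\tag{0.5.1}$$
whose pole order is one however large $d$ is. Siu uses such fields to differentiate jet differentials.

We differentiate a rational point $x$ instead. This is possible because $\partial/\partial a_\nu$ extends to a derivation of $K$. Differentiating $F(x)=0$ shows that the Veronese vector $x^d$, whose height is $d\,h(x)$, lies in a subspace of dimension at most $n$ and of height at most about $(n+1)h(x)$. The low pole order of (0.5.1) makes this impossible for $d>2n$ when $h(x)$ is large.

**0.6.** *Differentiation of the Harder–Narasimhan Flag.* For smaller $d$, the same argument shows that the tangent bundle of $\mathbb P^n$ is very unstable along $x$. The destabilizing linear subspace through $x$ is again a rational object, so it too can be differentiated. Doing so produces a subspace containing $x^d$ whose height is much smaller.

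Attaching an auxiliary line to a point is an idea of Voisin [Vo96], developed in [CR04]. The use of slopes to measure how special a rational point is appears in Peyre's work [Pe17].

**0.7.** *Use of the Theorems of Macaulay and Gotzmann.* The forms of small height vanishing at $x$ make up a graded ideal. We show that $x^d$ can lie in a subspace of very small height and moderate dimension only if this ideal defines a curve of small degree and small height through $x$. Bézout's theorem then forces the curve into $X$. The extraction of a curve from maximal growth of a Hilbert function follows [BGM94].

**0.8.** *Notations and Terminology.* In §§1–4, $k$ is an algebraically closed field of characteristic zero, $\Gamma$ is a smooth projective curve over $k$, and $L=k(\Gamma)$. We put $c=d-n-1$ and $t_+=\max(t,0)$.

Let $E=k^{n+1}$, let $R_m$ be the space of forms of degree $m$ on $E$, and let $E_m=S^mE$ be its dual. For a linear form $\ell$, the contraction $\iota_\ell:E_m\to E_{m-1}$ is dual to multiplication by $\ell$.

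An $L$-subspace $W$ of $E_m\otimes L$ is identified with the corresponding subbundle of $E_m\otimes\mathcal O_\Gamma$. Its *height* is $h(W)=-\deg W\ge0$. For a curve $Z$ or a finite scheme $Y$ in $\mathbb P^n_L$, with closure $\bar Z$ or $\bar Y$ in $\Gamma\times\mathbb P^n$, we put $h(Z)=\mathcal O(1)^2\cdot\bar Z$ and $h(Y)=\mathcal O(1)\cdot\bar Y$.

The *slopes* of a bundle on $\Gamma$ are its Harder–Narasimhan slopes, repeated according to rank. A morphism of bundles sends the part with slopes $>\tau$ into the part with slopes $>\tau$. In characteristic zero, the slopes of tensor products and symmetric powers are the corresponding sums of slopes [HL10, §§3.1–3.2].

## 1. Slopes of the Bundle of Slanted Vector Fields

**1.1.** *The Excess.* Let $x\in\mathbb P^n(L)$ have height $T$. Evaluation at $x$ spans a line subbundle $x^m$ of $E_m\otimes\mathcal O_\Gamma$, of degree $-mT$. Put
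$$Q_m=(E_m\otimes\mathcal O_\Gamma)/x^m .$$
The dual of $Q_d$ is the bundle of forms of degree $d$ vanishing at $x$. Equivalently, it is the bundle of vector fields $\sum b_\nu\,\partial/\partial a_\nu$ tangent to the universal hypersurface along $x$.

The slopes of $Q_1$ are nonnegative and have sum $T$. Let $\mu$ be the largest one.

For $\tau\ge0$, let $W_m(\tau)\supset x^m$ be the subbundle such that $W_m(\tau)/x^m$ is the part of $Q_m$ with slopes $>\tau$. Define the *excess*
$$g_m(\tau)=\sum_\sigma(\sigma-\tau)_+,$$
where $\sigma$ runs over the slopes of $Q_m$. In particular $g_0=0$. By the extremal property of the Harder–Narasimhan filtration, every subspace $W\supset x^m$ satisfies
$$g_m(\tau)\ \ge\ mT-h(W)-\tau(\dim W-1),\tag{1.1.1}$$
with equality for $W=W_m(\tau)$.

The fields (0.5.1) are products of monomials with linear forms vanishing at $x$, and they generate $Q_d^*$. The next lemma is a version of this fact that keeps track of slopes.

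**Lemma 1.2** (Filtered Generation by Fields of Pole Order One). *The annihilators $I_m=W_m(\tau)^\perp$ form a homogeneous ideal $I$ of $L[z]$. Hence $W_m(\tau)\subset S^mW_1(\tau)$, and $g_m(\tau)=0$ for $\tau\ge\mu$.*

*Proof.* For $\ell\in R_1$, contraction induces a morphism of bundles $Q_m\to Q_{m-1}$. Therefore $\iota_\ell W_m(\tau)\subset W_{m-1}(\tau)$, which says that $I$ is an ideal. It contains the ideal generated by $I_1$, and this gives the inclusion. For $\tau\ge\mu$ we have $W_1(\tau)=x$, so $W_m(\tau)=x^m$. ∎

**Lemma 1.3** (Bounded Excess). *Let $d\ge2$ and $0\le\tau<\mu$. Put $\Lambda=W_1(\tau)$ and $s=\dim\Lambda-1$. If $h(\Lambda)\ge(s+1)(\mu-\tau)$, then $g_d(\tau)\le T$.*

*Proof.* Let $\Lambda/\Lambda_0$ be the last Harder–Narasimhan quotient of $\Lambda$. Its slope is at most $-h(\Lambda)/(s+1)\le\tau-\mu$. All slopes of $\Lambda$ are $\le0$, so the slopes of $S^{d-1}\Lambda/S^{d-1}\Lambda_0$ are at most $\tau-\mu$. Also $x\not\subset\Lambda_0$, because every quotient of $\Lambda/x$ has positive degree.

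Write $W=W_d(\tau)\subset S^d\Lambda$. Contraction by linear forms vanishing at $x$ gives a morphism
$$Q_1^*\otimes(W/x^d)\longrightarrow S^{d-1}\Lambda .$$
The slopes of the source are $>\tau-\mu$. Hence the image lies in $S^{d-1}\Lambda_0$.

Let $w\in W$, and let $\ell'$ be a linear form over $L$ vanishing on $\Lambda_0$. For every $\ell$ vanishing at $x$ we get $\iota_\ell\iota_{\ell'}w=\iota_{\ell'}\iota_\ell w=0$. So $\iota_{\ell'}w$ is a multiple of $x^{d-1}$.

Thus the natural morphism $W\to(\Lambda/\Lambda_0)\otimes S^{d-1}\Lambda$ takes values in $(\Lambda/\Lambda_0)\otimes x^{d-1}$. It is nonzero on $x^d$, so its image has degree at most $-(d-1)T$. Its kernel has degree $\le0$. Therefore $h(W)\ge(d-1)T$, and the equality case of (1.1.1) gives $g_d(\tau)\le T$. ∎

## 2. Differentiation of Points and Flags in the Direction of the Coefficients

**2.1.** *The Setting.* From here through §4, $F=\sum a_\nu z^\nu$ has coefficients in $L$ and defines $X\subset\mathbb P^n_L$. We assume given derivations $\partial_\nu$ of $L$, not necessarily $k$-linear, and an effective divisor $D$ on $\Gamma$, such that
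$$\partial_\nu a_{\nu'}=\delta_{\nu\nu'},\qquad a_\nu\in H^0(\Gamma,\mathcal O(D)),\qquad \partial_\nu\mathcal O_{\Gamma,v}\subset\mathcal O(D)_v\quad\text{for all }v\in\Gamma.$$
Put $B=\deg D$. Constants in the notation $O(B)$ depend only on $n$ and $d$. In particular, $O(B)$ is zero when $D=0$.

**Proposition 2.2** (Lower Bound for the Excess). *Let $x\in X(L)$. Let $\Lambda\supset x$ be a subspace of $E\otimes L$ of dimension $s+1\ge1$, and put $\rho=\deg(\Lambda/x)=T-h(\Lambda)$. For every $\tau\ge0$,*
$$g_d(\tau)\ \ge\ cT-(n-1)\tau+n\rho-sT-s(n-s)\tau-O(B).\tag{2.2.1}$$
*In particular,*
$$cT\le(n-1)\mu+O(B).\tag{2.2.2}$$

*Proof.* Let $\mathrm{Fl}$ be the variety of pairs consisting of a point and an $s$-plane through it. It is defined over $\mathbb Q$ and has dimension $r=n+s(n-s)$. The pair $(x,\Lambda)$ is a morphism $f:\Gamma\to\mathrm{Fl}$. The bundle $f^*T_{\mathrm{Fl}}$ is an extension of $\mathrm{Hom}(\Lambda,E/\Lambda)$ by $\mathrm{Hom}(x,\Lambda/x)$, so
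$$\deg f^*T_{\mathrm{Fl}}=(s+1)T+n\,h(\Lambda).$$

Applying $\partial_\nu$ to the local coordinates of $f$ gives a section $\partial_\nu f$ of $f^*T_{\mathrm{Fl}}\otimes\mathcal O(D)$. Together these sections define a morphism
$$\psi:f^*\Omega_{\mathrm{Fl}}\longrightarrow E_d\otimes\mathcal O(D),\qquad \alpha\longmapsto\big(\alpha(\partial_\nu f)\big)_\nu .$$
Let $W$ be the $L$-subspace spanned by its image.

Normalize one coordinate of $x$ to be $1$ and apply $\partial_\nu$ to $F(x)=0$. This gives
$$x^\nu=-\sum_i\frac{\partial F}{\partial z_i}(x)\,\partial_\nu x_i .$$
Hence $x^d\subset W$.

Since $T_{\mathrm{Fl}}$ is globally generated, $\ker\psi$ embeds in a trivial bundle and has degree $\le0$. So the image of $\psi$ has degree at least $\deg f^*\Omega_{\mathrm{Fl}}$, and
$$h(W)\le(s+1)T+n\,h(\Lambda)+rB,\qquad \dim W\le r .$$
Substituting into (1.1.1) gives (2.2.1). For (2.2.2), take $s=0$ and $\tau=\mu$ and use Lemma 1.2. ∎

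## 3. Growth of the Excess with the Degree

**3.1.** *A General Hyperplane Section.* Fix $x\in X(L)$ with $T>0$, and fix $\tau>0$. We drop $\tau$ from the notation and put $\beta=T/\tau$.

Choose a general $\ell\in R_1$, with constant coefficients. Only finitely many open conditions on $\ell$ will be used. Conditions formulated over $L$ can also be met, because $R_1$ is Zariski dense in $R_1\otimes L$. Put
$$N_m=W_m\cap\ker\iota_\ell,\qquad r_m=\dim N_m=\dim_L\big(L[z]/(I,\ell)\big)_m .$$

The subspace $W'=\iota_\ell W_m$ contains $x^{m-1}$. Let $\lambda_m$ be the length of the cokernel of the morphism of bundles $W_m\to W'$. Then $h(W_m)=h(N_m)+h(W')+\lambda_m$. Applying (1.1.1) to $W_m$, with equality, and to $W'$, we obtain
$$g_m-g_{m-1}\ \le\ T-\tau r_m-h(N_m)-\lambda_m\qquad(m\ge1).\tag{3.1.1}$$

We use the following two special cases of classical theorems [BH93, Theorems 4.2.10 and 4.3.3].

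- (Macaulay) If $r_m\le m$, then $r_{m+1}\le r_m$.
- (Gotzmann) If $r_{m+1}=r_m=e\le m$, then the quotient of $L[z]$ by the ideal generated by $I_m$ and $\ell$ has dimension $e$ in every degree $\ge m$.

We also use that a scheme of length $e$ imposes independent conditions on forms of any degree $\ge e-1$.

**Lemma 3.2** (Increase of the Excess Requires a Curve through the Point). *Suppose that $1\le m\le d$, that $r_m=r_{m+1}=e\le m$, and that $g_m>g_{m-1}$. Then $e<\beta$, and $x$ lies on an $L$-irreducible curve $Z$ of degree at most $e$ with*
$$g_m-g_{m-1}\le g_1-(m-e)\,h(Z).$$

*Proof.* By (3.1.1) we have $e<\beta$ and $\lambda_m<T$.

Let $V\subset\mathbb P^n_L$ be the scheme defined by $I_m$. By Gotzmann's theorem, $Y=V\cap\{\ell=0\}$ is finite of length $e$. So $\dim V\le1$, and $Y$ is supported on the one-dimensional components of $V$.

The closure $\pi:\bar Y\to\Gamma$ is finite and flat. For $j\ge e-1$, the map $R_j\otimes\mathcal O_\Gamma\to\pi_*\mathcal O_{\bar Y}(j)$ is surjective on every fiber. Comparing dimensions in degree $m$, we find
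$$N_m=\big(\pi_*\mathcal O_{\bar Y}(m)\big)^* .$$
Thus the fiber of $N_m$ at $t\in\Gamma$ is the span of $\bar Y_t$ in $E_m$.

*Existence of the curve.* Suppose that no one-dimensional component of $V$ contains $x$. Then $x(t)$ lies in the closure of these components for only finitely many $t$. As $\ell$ is general, $\ell(x)$ has $T$ distinct zeros and they avoid this finite set.

At such a zero $t$, the scheme $\bar Y_t\sqcup\{x(t)\}$ has length $e+1\le m+1$. So $x(t)^m$ does not belong to the fiber of $N_m$, although it is killed by $\iota_\ell$. Hence $W_m/N_m\to W'$ degenerates at $T$ points, contrary to $\lambda_m<T$.

So some reduced one-dimensional component $Z$ of $V$ contains $x$. Since $Z\cap\{\ell=0\}\subset Y$, we have $\deg Z\le e$.

*The height of $N_m$.* A given curve lies in a family of hyperplanes of codimension at least two. So the general hyperplane $\ell=0$ contains no component of any fiber of $\bar Z\to\Gamma$. It follows that
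$$h(Z)=h(Z\cap\{\ell=0\})\le h(Y).$$
The bundle $\pi_*\mathcal O_{\bar Y}(e-1)$ is globally generated, and each twist by $\mathcal O(1)$ raises its degree by $h(Y)$. Therefore $h(N_m)\ge(m-e+1)h(Z)$, and (3.1.1) gives
$$g_m-g_{m-1}\le T-\tau e-(m-e+1)\,h(Z).\tag{3.2.1}$$

*The span of $Z$.* All geometric components of $Z$ pass through $x$, so $Z$ is geometrically connected and reduced. Its linear span $\Lambda\subset E\otimes L$ therefore has dimension at most $e+1$. Moreover, $\Lambda\cap\ker\ell$ is spanned by the distinct geometric points of $Z\cap\{\ell=0\}$.

The normalized heights of these points add up to $h(Z)$, so $h(\Lambda\cap\ker\ell)\le h(Z)$. The bundle $\Lambda^*$ has rank at least two and is generated by $R_1$, so its general section $\ell$ vanishes nowhere. Hence $h(\Lambda)=h(\Lambda\cap\ker\ell)\le h(Z)$.

Now (1.1.1) gives $g_1\ge T-h(Z)-\tau e$. Together with (3.2.1), this proves the lemma. ∎

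**Proposition 3.3** (Upper Bound for the Excess). *If $x$ lies on no curve of degree $<\beta$ contained in $X_{\bar L}$, then*
$$g_d\ \le\ \beta(T+g_1)+\frac{d\,g_1^2}{2T}+d\beta B .$$

*Proof.* Let $m_0$ be the least $m\ge1$ with $r_m\le m$, or $\infty$ if there is none. By Macaulay's theorem, $r_m$ is nonincreasing for $m\ge m_0$. We divide the increments $g_m-g_{m-1}$, $1\le m\le d$, into three groups.

(i) Suppose $m<m_0$. Then $r_m>m$, so by (3.1.1) these increments add up to at most
$$\sum_{j\ge1}(T-\tau j)_+\le\beta T/2 .$$

(ii) Suppose $m\ge m_0$ and $r_{m+1}<r_m$. The numbers $r_m$ that occur are distinct positive integers. So these increments also add up to at most $\beta T/2$.

(iii) For the remaining $m$, if the increment is positive, Lemma 3.2 gives a curve $Z$ through $x$ of degree at most $e<\beta$. By hypothesis, $F$ does not vanish on $Z$. Regard $F$ as a section of $\mathcal O(D)\boxtimes\mathcal O(d)$. Its divisor on $\bar Z$ contains the graph of $x$. Intersecting with $\mathcal O(1)$ gives
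$$T\le d\,h(Z)+\beta B .$$
So the increment is at most $\varphi(m)+\beta B$, where $\varphi(u)=\big(g_1-(u-\beta)_+T/d\big)_+$. Since $\varphi$ is nonincreasing,
$$\sum_{m\ge1}\varphi(m)\le\int_0^\infty\varphi(u)\,du=\beta g_1+\frac{d\,g_1^2}{2T}.$$

Adding the three contributions gives the proposition. ∎

## 4. Height Inequalities

**Proposition 4.1** (Height Bound outside Curves of Low Degree). *Let $d\ge n+40$. If $x\in X(L)$ lies on no curve of degree $<n/10$ contained in $X_{\bar L}$, then $T=O(B)$.*

*Proof.* Suppose that $T>0$ and that $B/T$ is smaller than a suitable constant depending on $n$ and $d$. We derive a contradiction. We have $c\ge39$, and (2.2.2) gives
$$\mu\ge cT/n .$$

*Step 1. More than half of the degree of $Q_1$ lies in slopes above $\mu/2$.* Apply (2.2.1) with $\tau=\mu/2$ to the subspace $\Lambda'$ for which $\Lambda'/x$ is the part of $Q_1$ of slope $\mu$. If this part has rank $s'\ge1$, we get
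$$g_d(\mu/2)\ge cT-\frac{n-1}2\mu+s'\Big(\frac{n+1}2\mu-T\Big)-O(B).$$
The expression in parentheses is positive, so we may replace $s'$ by $1$. Hence
$$g_d(\mu/2)\ge(c-1)T-O(B)>T .$$

Let $\Lambda=W_1(\mu/2)$ have dimension $s+1$, and put $\rho=\deg(\Lambda/x)$. By Lemma 1.3,
$$T-\rho=h(\Lambda)<(s+1)\mu/2 .$$
On the other hand, $\rho$ is a sum of $s$ slopes exceeding $\mu/2$, one of which is $\mu$. So $\rho\ge(s+1)\mu/2$. It follows that $\rho>T/2$ and $s\le2\rho/\mu$.

*Step 2. Comparison of the two bounds for the excess.* Now put $\tau=10T/n$, so that $\beta=n/10$, and put $\gamma=g_1(\tau)/T\le1$. By (1.1.1) and Step 1,
$$\gamma\ \ge\ \frac{\rho-s\tau}{T}\ \ge\ \frac\rho T\Big(1-\frac{2\tau}{\mu}\Big)\ \ge\ \frac12\Big(1-\frac{20}{39}\Big)\ >\ 0.24 .$$

Let $W_1(\tau)$ have dimension $s_1+1$. Then $\deg(W_1(\tau)/x)=\gamma T+s_1\tau\le T$, so $s_1\le(1-\gamma)n/10$. Applying (2.2.1) to $W_1(\tau)$ gives
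$$\frac{g_d(\tau)}T\ \ge\ c-10+n\gamma-\frac{(1-\gamma)n}{10}-O(B/T).$$
Proposition 3.3 gives
$$\frac{g_d(\tau)}T\ \le\ \frac{(1+\gamma)n}{10}+\frac{d\gamma^2}2+O(B/T).$$
Since $d\gamma^2\le n\gamma^2+c+1$, these two inequalities imply
$$n\Big(\gamma-\frac{\gamma^2}2-\frac15\Big)+\frac{c-21}2\ \le\ O(B/T).$$
For $0.24\le\gamma\le1$ the first term is positive. The second term is at least $9$. This is the required contradiction. ∎

**Proposition 4.2** (Height Bound outside Lines). *Let $n\ge3$ and $2d\ge3n+2$. If $x\in X(L)$ lies on no line contained in $X$, then $T=O(B)$.*

*Proof.* If $\mu\le T/2$, then (2.2.2) gives $(2d-3n-1)T\le O(B)$, and we are done.

Suppose $\mu>T/2$. Then the part of $Q_1$ of slope $\mu$ has rank one. It is $\Lambda/x$ for a line $\Lambda$ of height $\eta=T-\mu$, and the other slopes of $Q_1$ are at most $\eta$. Thus $W_1(\eta)=\Lambda$ and $W_d(\eta)\subset S^d\Lambda$. Put $\xi=\mu-\eta=T-2\eta$, so that $0<\xi\le T$.

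Let $-\epsilon_0\ge-\epsilon_1$ be the slopes of $\Lambda$, where $\epsilon_0\ge0$. The bundle $S^d\Lambda/x^d$ is isomorphic to $(\Lambda/x)\otimes S^{d-1}\Lambda$. Its slopes are
$$\sigma_j=\mu-j\epsilon_1-(d-1-j)\epsilon_0\qquad(0\le j\le d-1).$$
Since $\Lambda\not\subset X$, the form $F$ defines a nonzero morphism from this bundle to $\mathcal O(D)$. Hence $\sigma_{d-1}\le B$. Also $\sigma_0\le\mu$, and $\sigma_j$ is affine in $j$. Therefore
$$(\sigma_j-\eta)_+\le\xi\Big(1-\frac j{d-1}\Big)+B,\qquad\text{and so}\qquad g_d(\eta)\le\frac d2\,\xi+dB .$$

Compare this with (2.2.1) at $\tau=\eta$, first for the subspace $x$ and then for $\Lambda$. After substituting $2\eta=T-\xi$, the two inequalities become
$$(2d-3n-1)T\le(d-n+1)\xi+O(B),\tag{4.2.1}$$
$$(2d-3n-2)T+(3n-2-d)\xi\le O(B).\tag{4.2.2}$$

If $d\ge3n-2$, then (4.2.2) and $\xi\le T$ give $(d-4)T\le O(B)$, where $d\ge6$. If $d<3n-2$, then (4.2.2) gives $\xi=O(B)$, and (4.2.1) gives $T=O(B)$. ∎

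## 5. From Bounded Height to Finiteness

**5.1.** *Two Ways to Obtain the Setting of 2.1.* Let $X$ be very general. Complete $a=(a_\nu)$ to a transcendence basis of $K$, and let $\kappa\subset\mathbb C$ be the algebraic closure of the field generated by the added elements. Replacing $K$ by $K\kappa$, we may assume that $K$ is a finite extension of $\kappa(a)$. Each $\partial/\partial a_\nu$ extends uniquely to a $\kappa$-linear derivation $\partial_\nu$ of $\bar K$.

(a) Fix an index $\lambda$. Let $k$ be the algebraic closure of $\kappa(a_\nu:\nu\ne\lambda)$, and put $L=Kk$. This is the function field of a curve $\Gamma$ over $k$, and the $\partial_\nu$ preserve $k$ and $L$.

Cover $\Gamma$ by two affine open sets. Choose $D$ to bound the poles of the $a_\nu$ and, on each of the two sets, the poles of the derivatives of finitely many $k$-algebra generators. Then 2.1 holds. Denote the resulting height by $h_\lambda$.

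(b) Let $C$ be a smooth projective curve over $\kappa$. Take $k=\bar K$ and $\Gamma=C_k$. Extend the $\partial_\nu$ to $L=k(C)$ so that they vanish on $\kappa(C)$. They preserve $\mathcal O_C(C^\circ)\otimes_\kappa k$ for every affine open $C^\circ\subset C$, and hence every local ring of $\Gamma$. Thus 2.1 holds with $D=0$.

**Lemma 5.2** (Points of Bounded Height). *Let $S\subset\mathbb P^n(K)$ be a set on which every $h_\lambda$ is bounded. There is a finite-dimensional $\kappa$-subspace $U\subset K$ such that each point of $S$ has homogeneous coordinates in $U$.*

*Likewise, a subset of a finitely generated $\kappa$-subalgebra of $K$ on which every $h_\lambda$ is bounded spans a finite-dimensional $\kappa$-space.*

*Proof.* Let $(\omega_i)$ be a basis of $K$ over $\kappa(a)$, with dual basis $(\omega_i^*)$ for the trace form. Every $y\in K$ can be written as
$$y=\sum_i\mathrm{Tr}(y\omega_i^*)\,\omega_i .$$
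If $h_\lambda(y)$ is bounded, then the rational functions $\mathrm{Tr}(y\omega_i^*)$ have bounded degree in $a_\lambda$. Apply this, for every $\lambda$, to the ratios of the coordinates of a point, and clear denominators. This proves the first assertion.

For the second, there is a nonzero $p\in\kappa[a]$ such that the subalgebra and the $\omega_i^*$ are integral over $\kappa[a][1/p]$. The traces then lie in $\kappa[a][1/p]$ and have bounded degree. ∎

**Lemma 5.3** (Curves of Low Degree Do Not Cover). *If $d\ge n+1$, a very general $X$ is not covered by curves of degree $<n/10$.*

*Proof.* Consider integral curves $Z\subset\mathbb P^n$ of degree $e<n/10$ and geometric genus $g$ which span an $s$-plane. Put $j=e-s$ and $p=j(j+1)/2$.

A general hyperplane section of $Z$ imposes at least $\min(e,s+i-1)$ conditions on forms of degree $i\ge1$. By Castelnuovo's argument, it follows that $g\le p$, and that $Z$ imposes at least $de+1-p$ conditions on forms of degree $d$.

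Such a curve is determined by three pieces of data:

- its normalization with a line bundle of degree $e$, depending on at most $4g-3$ parameters when automorphisms are subtracted;
- an $(s+1)$-dimensional space of sections of that bundle, depending on at most $(s+1)j$ parameters;
- a linear embedding $\mathbb P^s\to\mathbb P^n$, depending on $(s+1)(n+1)-1$ parameters.

If these curves covered $X$, the triples $(y,Z,F)$ with $y\in Z\subset\{F=0\}$ would dominate the universal hypersurface. Counting dimensions would give
$$(de+1-p)+(n-2)\le4p-4+(s+1)j+(s+1)(n+1).$$
Since $d\ge n+1$, this implies
$$(n+1)j\le j\Big(s+1+\frac52(j+1)\Big)-2 .$$
That is impossible, because $s+1+\frac52(j+1)\le 2+\frac52e\le n+1$. ∎

**5.4.** *Proof of Theorems 0.1 and 0.2.* Let $X'$ be the union of the curves of degree $<n/10$ in $X$ for Theorem 0.1, and the union of the lines in $X$ for Theorem 0.2. Chow varieties are projective, so $X'$ is closed and is defined over $\mathbb Q(a)$. Its formation commutes with extension of the ground field. In the case of Theorem 0.1, $X'\ne X$ by Lemma 5.3.

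Apply Proposition 4.1 or 4.2 in the setting 5.1(a). It shows that every $h_\lambda$ is bounded on $X(K)-X'$. By Lemma 5.2, all these points come from $\kappa$-points of the projective $\kappa$-scheme
$$\mathcal S=\{x\in\mathbb P(U^{n+1}):F(x)=0\}.$$

Suppose $X(K)-X'$ is infinite. Then some irreducible component of $\mathcal S$ contains two $\kappa$-points giving distinct points of $X(K)-X'$. Join them by an irreducible curve and let $C$ be its normalization. We obtain a nonconstant morphism $C_{\bar K}\to X_{\bar K}$ whose image is not contained in $X'$.

In the setting 5.1(b), this morphism is a point of $X(L)-X'$ with $T>0$. But $B=0$ there, so Proposition 4.1 or 4.2 gives $T=0$. This contradiction proves that $X(K)-X'$ is finite.

Finally, it is classical that a very general $X$ contains a line if and only if $d\le2n-3$. A line has infinitely many points over a finite extension of $\mathbb Q(a)$. Since $2n-2\ge(3n+2)/2$ for $n\ge6$, the last assertion of Theorem 0.2 follows. ∎

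## 6. Integral Points of the Complement

We return to the setting of 2.1. Let $\Sigma\subset\Gamma$ be finite, and assume in addition that
$$\partial_\nu u/u\in\mathcal O(D)_v\qquad\text{for all }u\in L^*\text{ and }v\in\Sigma.\tag{6.0.1}$$
Call $x\in\mathbb P^n(L)$ *integral* if, for each $v\notin\Sigma$, the value $F(x)$ is a unit at $v$ when the coordinates of $x$ are scaled to be primitive at $v$.

**Proposition 6.1** (Large Integral Points Lie on Small Lines). *Let $n\ge2$ and $d\ge2n+1$. An integral point $x$ with $T>4B$ lies on a line $\Lambda$ with $h(\Lambda)\le2B$.*

*Proof.* The vectors
$$\theta_\nu=\partial_\nu x-\frac1d\,\frac{\partial_\nu(F(x))}{F(x)}\,x$$
are multiplied by $u$ when the coordinates of $x$ are multiplied by $u\in L^*$. Scaling $x$ to be primitive at each place in turn, we see that they are sections of $E\otimes x^*\mathcal O(1)\otimes\mathcal O(D)$. Hence they define a morphism
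$$E^*\otimes x^*\mathcal O(-1)\longrightarrow E_d\otimes\mathcal O(D).$$
By Euler's identity, $\nabla F(x)\cdot\theta_\nu=-x^\nu$. So the subspace $W$ spanned by the image contains $x^d$. As in Proposition 2.2, we have $\dim W\le n+1$ and $h(W)\le(n+1)(T+B)$.

Now (1.1.1) at $\tau=\mu$ gives $(d-n-1)T\le n\mu+(n+1)B$. Hence $T-\mu\le2B<T/2$. The part of $Q_1$ of slope $\mu$ therefore has rank one, and it defines a line through $x$ of height $T-\mu$. ∎

**6.2.** *Proof of Theorem 0.3.* An $A$-point is a point $x$ for which all the quotients $y_\nu=x^\nu/F(x)$ belong to $A$. Let $K$ be the fraction field of $A$, enlarged as in 5.1.

We use that every line meets $X$ in a finite set of at least three distinct points. Indeed, a line with two marked points depends on $2n$ parameters. Prescribing the restriction of $F$ to it up to a scalar imposes $d>2n$ conditions.

*The heights are bounded.* In the setting 5.1(a), choose $\Sigma$ so that the elements of $A$ are regular outside $\Sigma$. Replacing $D$ by $D+\Sigma$ ensures (6.0.1). Every $A$-point $x$ is integral. By Proposition 6.1, we may assume that $x$ lies on a line $\Lambda$ of height at most $2B$. In the rest of this step, "bounded" means bounded independently of $x$.

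The echelon basis of $\Lambda$ has bounded height. Hence so do the coefficients and the roots of $F|_\Lambda$ in that basis. The roots generate an extension of $L$ of degree at most $d!$. Outside a bounded number of places, the basis has good reduction and distinct roots have distinct reductions, so this extension is unramified there. In particular, its genus is bounded.

Let $y$ be the cross-ratio of $x$ with three distinct roots. Since $x$ is integral, $y$ and $1-y$ are units outside a bounded number of places. The $abc$ theorem for function fields [Ma84] states that a nonconstant such $y$ has degree at most $2g-2$ plus the number of those places, where $g$ is the genus. So the height of $y$ is bounded, and hence so is $h_\lambda(x)$.

*The points lie on finitely many lines.* By the second part of Lemma 5.2, all the $y_\nu$ lie in one finite-dimensional $\kappa$-space $U$. The equations of $\mathbb P^n-X$ in the coordinates $y_\nu$ define an affine $\kappa$-scheme $\mathcal S$ of solutions with entries in $U$.

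A morphism $C^\circ\to\mathcal S$ from a smooth affine curve gives a morphism $C^\circ_{\bar K}\to\mathbb P^n-X$. This is an integral point in the setting 5.1(b), where $C$ is the completion of $C^\circ$ and $\Sigma=C-C^\circ$. Condition (6.0.1) holds with $D=0$, because each point of $\Sigma$ has a uniformizer in $\kappa(C)$.

By Proposition 6.1, the morphism is constant or has its image in a line of height zero, that is, a line defined over $\bar K$. Any three points of an irreducible variety lie on an irreducible curve. Hence each irreducible component of $\mathcal S$ contributes only collinear points, and the $A$-points lie on finitely many lines.

*Conclusion.* Each of these lines meets $X$ in at least three points. After enlarging $A$ to another finitely generated ring, the cross-ratio turns the $A$-points on such a line into solutions of $u+u'=1$ in units of $A$. By Lang's theorem [La60], this equation has finitely many solutions in a finitely generated domain of characteristic zero. ∎
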